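\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The symplectic Calabi--Yau equation]{The Calabi--Yau equation on asymptotically locally Euclidean almost complex four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Donaldson's conjectured estimates for the symplectic Calabi--Yau equation on four-manifolds that are locally Euclidean at infinity and contain no pseudoholomorphic sphere. No symmetry, curvature or smallness condition is imposed. In particular, Yau's theorem holds for every tamed almost complex structure on $\R^4$ and every volume form that are standard at infinity. The main step shows that a movable pseudoholomorphic sphere forces the existence of strictly plurisubharmonic functions away from it.
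\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\Omega)$ be a connected symplectic four-manifold and $J$ an almost complex structure tamed by $\Omega$, so that $\chi:=\Omega^{(1,1)}$ is an almost Hermitian metric. Given a positive volume form $\sigma$, the symplectic Calabi--Yau equation asks for a real $2$-form $\omega$ with
\begin{equation}\label{CY}
\begin{cases}
\ \omega^2=\sigma,\\
\ \omega \text{ is a positive $(1,1)$-form with respect to } J,\\
\ \omega-\Omega \text{ is exact}.
\end{cases}
\end{equation}
All objects are smooth unless stated otherwise.

On a compact K\"ahler surface, \eqref{CY} was solved by Yau \cite{Yau78}. Donaldson \cite{Don06} conjectured that on any closed four-manifold its solutions satisfy $C^\infty$ a priori bounds in terms of $(\Omega,J,\sigma)$. Weinkove \cite{Wei07} treated almost K\"ahler structures with small Nijenhuis tensor. Tosatti--Weinkove--Yau \cite{TWY08} proved the conjecture under a curvature positivity condition, and reduced it in general to an exponential integral bound for a potential function. Guo--Phong \cite{GP24} weakened this to an $L^1$ bound. The equation has also been solved for invariant data on torus bundles \cite{TW11,FLSV13,BFV15}. A proof that taming implies compatibility, one of Donaldson's intended applications, was recently announced in \cite{OAI26}.

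Much more is known if the unknown form need not be closed. Chu--Tosatti--Weinkove \cite{CTW19} solved the Monge--Amp\`ere equation for $\chi+\ddbar u$ on every compact almost Hermitian manifold. Chu--Huang--Zhang \cite{CHZ21} extended the estimates to the concave equations of Sz\'ekelyhidi \cite{Sze18}. In these works the potential, compared with a subsolution, absorbs the errors caused by non-integrability. Equation \eqref{CY} has no such potential.

We study \eqref{CY} in the asymptotically locally Euclidean setting, whose K\"ahler theory is due to Tian--Yau \cite{TY91}, Bando--Kobayashi \cite{BK90} and Joyce \cite{Joy01}. Let $J_E$ and $\omega_E=\ddbar|z|^2$ be the standard structures on $\C^2$, and let $\Gamma\subset U(2)$ be a finite group acting freely on $S^3$. A \emph{$J$-sphere} is a non-constant $J$-holomorphic map from $S^2$. Our assumptions are:
\begin{enumerate}[(i)]
\item outside a compact set, $(X,\Omega,J,\sigma)$ is isomorphic to the Euclidean end $(\{|z|>R_0\}/\Gamma,\omega_E,J_E,\omega_E^2)$;
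\item $X$ contains no $J$-sphere.
\end{enumerate}
If $\Omega$ is exact, then (ii) holds for every tamed $J$. This covers $\R^4$, $T^*S^2$, $T^*\mathbb{RP}^2$ and the Milnor fibres of the ADE singularities. If $(X,\Omega)$ is minimal, (ii) holds for an open dense set of $J$ (Remark \ref{generic}). We call a solution \emph{decaying} if $\omega-\Omega$ and all its derivatives are square integrable.

The analogue of Donaldson's conjecture holds in this setting.

\begin{theorem}\label{estimate}
Assume {\rm(i)} and {\rm(ii)}. Every decaying solution of \eqref{CY} satisfies
\[
C^{-1}\chi\le\omega\le C\chi,\qquad \|\omega\|_{C^k(X,\chi)}\le C_k\quad(k\ge1).
\]
The constants are uniform when $(\Omega,J,\sigma)$ ranges over a $C^\infty$-compact family of such data that agree outside a fixed compact set.
\end{theorem}

The continuity method then gives a Calabi--Yau theorem.

\begin{theorem}\label{existence}
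Assume {\rm(i)} and {\rm(ii)}. Then \eqref{CY} has a unique solution with $\omega-\Omega\in L^2$, and this solution is decaying.
\end{theorem}

\begin{corollary}
Let $J$ be any almost complex structure on $\R^4$ tamed by $\omega_E$, and $\sigma$ any positive volume form, both standard outside a compact set. There is a unique $J$-compatible symplectic form $\omega$ with $\omega^2=\sigma$ and $\omega-\omega_E\in L^2$.
\end{corollary}

To our knowledge, this is the first existence theorem for \eqref{CY} in which the tamed structure is arbitrary on an arbitrarily large region. The substitute for the potential comes from the following result.

\begin{theorem}\label{psh}
Let $(N,J)$ be a closed connected almost complex four-manifold tamed by a symplectic form, and let $K\subset N$ be a compact set containing no $J$-sphere. Suppose that some immersed $J$-sphere with $c_1\ge2$ is disjoint from $K$. Then there is a strictly $J$-plurisubharmonic function on a neighborhood of $K$.
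\end{theorem}

Theorem \ref{psh} also solves a Levi problem, and it localizes Donaldson's conjecture on $\CP^2$ to a single line.

\begin{corollary}\label{further}
\begin{enumerate}
\item Let $J$ be tamed by $\omega_E$ on an open set $W\subset\R^4$. Every compact subset of $W$ has a strictly $J$-plurisubharmonic function on a neighborhood. Every Levi convex domain $D\Subset W$ with $C^3$ boundary is Stein, that is, it has a strictly $J$-plurisubharmonic exhaustion.
\item Let $J$ be tamed by the Fubini--Study form $\Omega$ on $\CP^2$, and let $U$ be an open neighborhood of a $J$-holomorphic line. Solutions of \eqref{CY} satisfy
\[
\sup_{\CP^2}\tr_\chi\omega\le C\sup_U\tr_\chi\omega,
\]
with $C$ locally uniform in $(J,\sigma)$. A bound for $\omega$ on $U$ therefore gives $C^\infty$ bounds on $\CP^2$.
\end{enumerate}
\end{corollary}

We do not settle Donaldson's conjecture for closed manifolds, and we do not know whether (ii) can be removed from Theorem \ref{existence}.

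Let us outline the proofs. If the function in Theorem \ref{psh} does not exist, duality gives a compact set $Z\subset K$ on which the local maximum principle holds. This step follows Sullivan \cite{Sul76} and Sibony \cite{Sib17}; see also Shcherbina \cite{Shc20}. We show that a family of immersed $J$-spheres cannot make a first contact with $Z$. On the other hand, after $J$ is perturbed away from $K$, the given sphere can be moved through immersed spheres to any prescribed point of $Z$. The deformation theory used here is that of Gromov \cite{Gro85}, McDuff \cite{McD92} and Hofer--Lizan--Sikorav \cite{HLS97}.

For Theorem \ref{estimate}, we combine the resulting function with an inequality of \cite{TWY08}. The barrier is necessarily unbounded, and we arrange that it grows like $\log|z|$. Thus $\Lambda=\sup_X\tr_\chi\omega$ is bounded by a power of any radius $R$ beyond which $\omega$ is already controlled. Using Lelong's monotonicity formula and Savin's small perturbation theorem \cite{Sav07}, we show that $R$ can be taken of order $(\log\Lambda)^{1/2}$. These two inequalities bound $\Lambda$.

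Section \ref{prelim} collects notation and the results we quote. Theorem \ref{psh} is proved in Section \ref{sec psh}, and the bound for $\Lambda$ in Section \ref{second}. Section \ref{higher} treats the derivatives of $\omega$, and Section \ref{applications} contains the applications.

\section{Preliminaries}\label{prelim}

\subsection{Notations}
Put $d^cf=-df\circ J$ and $\ddbar f=\frac12(dd^cf)^{(1,1)}$. The Levi form is $\Lv f(v)=dd^cf(v,Jv)$. The function $f$ is plurisubharmonic if $\Lv f\ge0$, and strictly so if $\Lv f(v)>0$ for $v\ne0$. In coordinates,
\begin{equation}\label{Levi}
\Lv f(v)=D^2f(v,v)+D^2f(Jv,Jv)+df\big((D_{Jv}J)v-(D_vJ)Jv\big).
\end{equation}
For a function $\theta$ of one variable,
\begin{equation}\label{chain}
\Lv(\theta\circ f)(v)=\theta'\Lv f(v)+\theta''\big(df(v)^2+df(Jv)^2\big).
\end{equation}
For a positive $(1,1)$-form $\omega$ we write
\[
\tau=\tr_\chi\omega=\frac{2\,\omega\wedge\chi}{\chi^2},\qquad Lf=\tr_\omega\ddbar f.
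\]
The self-dual forms of the metric $\omega(\cdot,J\cdot)$ are spanned by $\omega$ and the $J$-anti-invariant forms. We denote by $\Pi_J$ the projection of a $2$-form to its anti-invariant part.

Under (i), put $r=|z|$. After rescaling, we assume $R_0<1$. For $R\ge1$, let $X_R$ be the compact region bounded by $\{r=R\}$. Sobolev spaces $H^k$ are defined using $\chi$.

\subsection{Known results}
The first is the pointwise inequality behind \cite[Theorem 3.1]{TWY08}. In the Euclidean case it is the classical inequality of Aubin and Yau.

\begin{proposition}[{\cite[Section 3]{TWY08}}]\label{TWY}
Let $\omega$ be a closed positive $(1,1)$-form with $\omega^2=\sigma$. On each compact set,
\[
L\log\tau\ge-C\tr_\omega\chi,
\]
where $C$ depends only on bounds for $\chi^{-1}$ and for finitely many derivatives of $\chi$, $J$ and $\log(\sigma/\chi^2)$. Where $(\chi,J,\sigma)$ is Euclidean, $L\log\tau\ge0$.
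\end{proposition}

\begin{proposition}[{\cite[Theorem 1.1]{Sav07}}]\label{Savin}
There is $\ve_0>0$ with the following property. If $w$ is smooth on the unit ball of $\C^2$, $|w|\le\ve_0$, and $(\delta_{ij}+w_{i\bar j})$ is positive with determinant $1$, then $\sum_i w_{i\bar i}(0)\le1$.
\end{proposition}

Savin's theorem requires an operator that is degenerate elliptic everywhere, and is smooth and uniformly elliptic near $0$. Here we apply it to the operator equal to $\det(\delta_{ij}+w_{i\bar j})-1$ when this matrix is non-negative, and to $-1$ otherwise.

\begin{proposition}[\cite{RS84}]\label{Liouville}
A K\"ahler form on $\C^2$ that is uniformly equivalent to $\omega_E$ and has constant determinant has constant coefficients.
\end{proposition}

By Lisca \cite{Lis98}, a symplectic filling of a contact three-manifold that admits positive scalar curvature has $b^+=0$. Since $\partial X_1=S^3/\Gamma$ is also a rational homology sphere, (i) implies that
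\begin{equation}\label{negative}
\text{the intersection form of $X$ is negative definite.}
\end{equation}
We also use Gromov compactness, the adjunction inequality, the similarity principle and the Sard--Smale construction of regular almost complex structures, all as in \cite{MS12}.

\subsection{Square integrable forms}
Assume (i). Let $\mathcal E$ be the $L^2$-closure of the space of differentials of compactly supported $1$-forms. By Stokes' theorem,
\begin{equation}\label{null}
\int_X\alpha\wedge\alpha=0\qquad\text{for }\alpha\in\mathcal E.
\end{equation}

\begin{lemma}\label{L2}
Let $\alpha\in L^2$ be a smooth closed $2$-form. Then $\int_X\alpha\wedge\alpha\le0$. Moreover, $\alpha\in\mathcal E$ if and only if $\alpha$ is exact.
\end{lemma}

\begin{proof}
The shell $A_R=\{R\le r\le2R\}$ has $b_1=b_2=0$. By scaling, $\alpha=d\beta$ on $A_R$ with $\|\beta\|_{L^2(A_R)}\le CR\|\alpha\|_{L^2(A_R)}$. Let $\theta$ be a cut-off function equal to $1$ near $r=R$ and to $0$ near $r=2R$, with $|d\theta|\le C/R$. Define $\alpha_R$ to be $\alpha$ on $X_R$, $d(\theta\beta)$ on $A_R$, and zero elsewhere. These forms are closed and compactly supported, and $\alpha_R\to\alpha$ in $L^2$. The inequality follows from \eqref{negative}.

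If $\alpha=d\gamma$, we can change $\gamma$ by an exact form so that $\gamma=\beta$ on $A_R$. Then $\alpha_R$ has a compactly supported primitive, so $\alpha\in\mathcal E$. Conversely, elements of $\mathcal E$ pair to zero with closed compactly supported forms, so the smooth ones are exact by Poincar\'e duality.
\end{proof}

\section{Strictly plurisubharmonic functions}\label{sec psh}

\subsection{Local maximum sets}
A non-empty compact set $Z\subset N$ is a \emph{local maximum set} if no function that is strictly plurisubharmonic near a point $x\in Z$ has a local maximum on $Z$ at $x$. By \eqref{Levi}, this property depends only on the $1$-jet of $J$ along $Z$.

\begin{lemma}\label{duality}
If no function is strictly plurisubharmonic near the compact set $K$, then $K$ contains a local maximum set.
\end{lemma}

\begin{proof}
Let $S$ be the set of unit tangent vectors at points of $K$. The subspace $\{\Lv f:f\in C^\infty(N)\}$ of $C(S)$ misses the open cone of positive functions. By the Hahn--Banach theorem, some probability measure $\mu$ on $S$ satisfies $\int\Lv f\,d\mu=0$ for all $f$. Let $Z$ be the projection of its support to $N$.

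Suppose that $f$ is strictly plurisubharmonic near a closed coordinate ball $\overline B$ centered at $x\in Z$, and that $f\le f(x)=0$ on $Z\cap\overline B$. After subtracting a small multiple of $|\cdot-x|^2$, we have $f<-\delta$ on $Z\cap\partial B$ for some $\delta>0$. Choose a convex $\theta$ that vanishes on $(-\infty,-\delta]$ and has $\theta'>0$ elsewhere. Then $\theta\circ f$ vanishes near $Z\cap\partial B$. Hence there is $g\in C^\infty(N)$ equal to $\theta\circ f$ near $Z\cap\overline B$ and to $0$ near $Z\setminus B$. By \eqref{chain}, $\Lv g$ is non-negative over $Z$ and positive near $x$. So $\int\Lv g\,d\mu>0$, a contradiction.
\end{proof}

\subsection{A continuity principle}
For non-integrable $J$, the logarithm of the distance to a $J$-curve need not have Levi form bounded on either side; compare \cite{Ros10}. A pole of higher order, with a suitable weight, absorbs the error.

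\begin{lemma}\label{pole}
Let $J$ be an almost complex structure near the disc $\{|\zeta|\le1,\,w=0\}\subset\C^2$, equal to $J_E$ on $\{w=0\}$. There are $M,\ve>0$, depending only on a $C^2$ bound for $J$ on a fixed neighborhood of the disc, such that
\[
f=|w|^{-2}e^{\varphi},\qquad\varphi=e^{M(\re\zeta+1)},
\]
is strictly $J$-plurisubharmonic on $\{|\zeta|\le1,\ 0<|w|\le\ve\}$.
\end{lemma}

\begin{proof}
Constants $C$ below are independent of $M\ge2$. Note that $\varphi\ge1$. Given $M$, take $\ve$ so small that $\ve M^2\varphi\le1$. For a tangent vector $v=(v_1,v_2)\ne0$, put $b=|v_2|/|w|$. Since $J=J_E$ on $\{w=0\}$,
\[
|J-J_E|\le C|w|,\qquad |D_vJ|+|D_{Jv}J|\le C|w|(b+|v|).
\]
The function $h=-\log|w|^2$ has $dh(v)=-2\re(v_2/w)$ and $D^2h(v,v)=2\re(v_2^2/w^2)$. Also
\begin{equation}\label{Jv}
(Jv)_2/w=\sqrt{-1}\,v_2/w+O(|v|).
\end{equation}
The terms of size $b^2$ therefore cancel in \eqref{Levi}, and we obtain
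\[
\Lv h(v)\ge-C(b+|v|)|v|,\qquad
\Lv\varphi(v)\ge M^2\varphi|v_1|^2-C(b+|v|)|v|.
\]
Put $H=h+\varphi$ and $q=(dH(v)^2+dH(Jv)^2)^{1/2}$. By \eqref{Jv},
\[
b\le q+CM\varphi|v|.
\]
Hence $|v|\le|v_1|+\ve b\le|v_1|+\ve q+C|v|/M$. For large $M$ this gives $|v_1|^2\ge\frac18|v|^2-\ve^2q^2$. Since $f=e^H$, \eqref{chain} yields
\[
\frac{\Lv f(v)}{f}=\Lv H(v)+q^2
\ge(1-\ve)q^2-Cq|v|+\Big(\frac{M^2}{8}-CM\Big)\varphi|v|^2.
\]
This is positive for $M$ large.
\end{proof}

\begin{lemma}\label{continuity}
Let $Z\subset N$ be a local maximum set, and $u_t$, $t\in[0,1]$, a smooth family of immersed $J$-spheres, none contained in $Z$. If $u_0$ misses $Z$, then so does every $u_t$.
\end{lemma}

\begin{proof}
Otherwise let $t_0>0$ be the first time at which $u_t$ meets $Z$. Choose an affine coordinate $\zeta$ on $S^2$ with $u_{t_0}^{-1}(Z)\subset\{|\zeta|<1\}$. For $t$ near $t_0$, choose a smooth family of nowhere tangent vector fields $\nu_t$ along $u_t|_{\{|\zeta|\le2\}}$, and put
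\[
\Phi_t(\zeta,w)=\exp_{u_t(\zeta)}\big(\re w\cdot\nu_t+\im w\cdot J\nu_t\big).
\]
These maps are local diffeomorphisms near $\{w=0\}$, and $\Phi_t^*J=J_E$ on $\{w=0\}$. Lemma \ref{pole} applies to them with fixed $M$ and $\ve$. Set
\[
Z_t=\Phi_t^{-1}(Z)\cap\{|\zeta|\le1,\ |w|\le\ve\}.
\]
After decreasing $\ve$, the set $Z_t$ misses $\{|\zeta|=1\}$ for all $t$ near $t_0$.

For $t<t_0$ the set $Z_t$ also misses $\{w=0\}$. If it is non-empty, $f$ attains a maximum on it, and by the local maximum property this happens where $|w|=\ve$. Thus $|w|\ge c$ on $Z_t$, with $c>0$ independent of $t<t_0$. But $\Phi_{t_0}(\zeta_0,0)\in Z$ for some $|\zeta_0|<1$. By the inverse function theorem this point has $\Phi_t$-preimages that converge to $(\zeta_0,0)$ as $t\to t_0$, a contradiction.
\end{proof}

\subsection{Moving the sphere}
Let $u$ be a $J$-sphere with distinct marked points $\zeta_1,\dots,\zeta_m$, and let $D_u:W^{1,p}\to L^p$, $p>2$, be the linearized Cauchy--Riemann operator. The problem of prescribing the images of the marked points has linearization
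\[
\mathbf D(\xi,v_1,\dots,v_m)=\Big(D_u\xi,\ \big(\xi(\zeta_i)+du(v_i)\big)_{i=1}^m\Big),\qquad v_i\in T_{\zeta_i}S^2.
\]
Its real index is $6+2(c_1(u)-1-m)$. The first part of the next lemma is automatic transversality \cite{Gro85,HLS97}.

\begin{lemma}\label{automatic}
Let $m=c_1(u)-1\ge0$. If $u$ is immersed, then $\mathbf D$ is surjective. Otherwise its cokernel has dimension at least $2$.
\end{lemma}

\begin{proof}
The index is $6$. Each holomorphic vector field $V$ on $S^2$ gives the kernel element $(du(V),(-V(\zeta_i))_i)$, and these span six real dimensions.

Suppose $u$ is immersed. The normal part of a kernel element solves a linear Cauchy--Riemann equation in a line bundle of degree $m-1$ and vanishes at $m$ points. Zeros of a non-trivial solution count positively, so the normal part is zero. The kernel thus has dimension exactly $6$.

Suppose $du(\zeta_0)=0$. If $\zeta_0=\zeta_i$ is marked, then $\xi=0$ with $v_i$ arbitrary gives two more kernel dimensions. If $\zeta_0$ is not marked, we may allow $V$ a simple pole at $\zeta_0$. Indeed, in a coordinate $\zeta=s+\sqrt{-1}s'$ centered at $\zeta_0$, the equation gives $\partial_su=a\zeta+O(|\zeta|^2)$, so $du(V)$ is Lipschitz. In both cases the kernel has dimension at least $8$.
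\end{proof}

\begin{proposition}\label{move}
In the situation of Theorem \ref{psh}, let $x\in K$. There are a tamed structure $J'$, agreeing with $J$ to infinite order along $K$, and a smooth family $u_t$, $t\in[0,1]$, of immersed $J'$-spheres such that $u_0$ misses $K$ and $u_1$ passes through $x$.
\end{proposition}

\begin{proof}
Let $A$ be the class of the given sphere, and $m=c_1(A)-1\ge1$. Choose distinct points $p_1,\dots,p_m$ on this sphere. Choose a path $\gamma$ in $N\setminus\{p_1,\dots,p_{m-1}\}$, defined on an open interval containing $[0,1]$, with $\gamma(0)=p_m$ and $\gamma(1)=x$.

\medskip\noindent{\bf Step 1.} \emph{Choice of $J'$.}
Consider tamed structures $J'$ that agree with $J$ to infinite order along $K$. No $J'$-sphere lies in $K$. So every simple $J'$-sphere $u$ has a non-empty open set of injective points mapped into $N\setminus K$.

The operator $\mathbf D$ becomes surjective once variations of $J'$ supported in $N\setminus K$ are added. To see this, it suffices to show that these variations, together with $D_u\xi$ for $\xi$ vanishing at the marked points, span $L^p$. Their span is closed. An element of the dual space annihilating it solves $D_u^*\eta=0$ away from the marked points and vanishes on the open set above. By unique continuation it is zero.

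Consider the moduli spaces of unparametrized simple $J'$-spheres with marked points sent to some of $p_1,\dots,p_{m-1},\gamma(t)$, where $t$ is a variable. By the Sard--Smale theorem, there are $J'$ arbitrarily close to $J$ for which all of them are cut out transversally. With $k$ marked points the dimension is $2(c_1-1-k)$, plus $1$ if $\gamma(t)$ is used. A non-empty moduli space therefore has
\begin{equation}\label{count}
c_1\ge1+k.
\end{equation}
By Lemma \ref{automatic}, for $J'$ close to $J$ the given sphere deforms to an immersed $J'$-sphere $u_0$ through $p_1,\dots,p_m$ that still misses $K$. Being immersed, $u_0$ is simple.

\medskip\noindent{\bf Step 2.} \emph{Compactness.}
Let $\mathcal M$ be the moduli space in class $A$ with all $m$ constraints and with $t\in[0,1]$. Consider a stable map that is a Gromov limit of elements of $\mathcal M$. Its non-constant components are $d_j$-fold covers of simple spheres $s_j$, $1\le j\le l$. Assign each constraint to one $s_j$ that passes through it, and let $k_j$ be the number assigned to $s_j$. By \eqref{count},
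\[
m+1=\sum_jd_jc_1(s_j)\ge\sum_jd_j(1+k_j)\ge l+m.
\]
Hence $l=d_1=1$. There is no constant component, because a terminal one would carry two marked points with distinct images. So the limit lies in $\mathcal M$, and $\mathcal M$ is compact.

\medskip\noindent{\bf Step 3.} \emph{Lifting the path.}
Since $\mathcal M$ is cut out transversally with one real parameter $t$, the cokernel of $\mathbf D$ has dimension at most $1$ at each of its points. By Lemma \ref{automatic}, every sphere in $\mathcal M$ is immersed and $\mathbf D$ is surjective. Thus $\mathcal M\to[0,1]$ is a proper local diffeomorphism, hence a covering. The lift of $[0,1]$ starting at $u_0$ is the required family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{psh}]
If the conclusion fails, Lemma \ref{duality} gives a local maximum set $Z\subset K$. Apply Proposition \ref{move} with $x\in Z$. The set $Z$ is also a local maximum set for $J'$, and it contains no $J'$-sphere. The family $u_t$ contradicts Lemma \ref{continuity}.
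\end{proof}

\begin{remark}
The absence of closed curves alone does not give a strictly plurisubharmonic function. McDuff \cite{McD91} constructed compact connected exact symplectic four-manifolds with disconnected convex boundary. Choose a compatible $J$ making the boundary strictly pseudoconvex. A strictly plurisubharmonic function could then be modified to a strictly plurisubharmonic defining Morse function. Its indices would be at most $2$, forcing the boundary to be connected.
\end{remark}

\subsection{The barrier on $X$}

\begin{proposition}\label{barrier}
Assume {\rm(i)} and {\rm(ii)}. Every compact subset of $X$ has a strictly plurisubharmonic function on a neighborhood. Moreover, there is a plurisubharmonic function $\psi\ge-1$ on $X$ that is strictly plurisubharmonic on $X_1$ and equals $10\log(r/2)$ for $r\ge3$.
\end{proposition}

\begin{proof}
Let $Y$ be the projective surface obtained from $\CP^2/\Gamma$ by resolving its singular points at infinity. It contains $\C^2/\Gamma$. Embed $Y$ in a projective space. That space carries closed semipositive $(1,1)$-forms that vanish near the image of $0\in\C^2/\Gamma$ and are positive outside any prescribed neighborhood of it. Pulling one back and dilating the coordinates of $\C^2$, we get a closed semipositive form $\eta$ on $Y$ that vanishes on $\{r\le2\}$ and is positive outside $\{r\le R\}$, for some $R$.

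Replace $\{r\le1\}\subset Y$ by $X_1$. This gives a closed almost complex manifold $(N,J)$ containing $X$, to which $\eta$ extends by zero. Cutting off a primitive of $\omega_E$ on the end gives a closed form $\Omega_1$ on $N$ equal to $\Omega$ on $X_{2R}$. For large $C$, the form $\Omega_1+C\eta$ tames $J$.

Given a compact set $K\subset X$, consider the projective line $z_2=y_0z_1+c$ with $y_0$ generic and $|c|$ large. Its image in $N$ misses $K$. The stabilizer of its point at infinity consists of the scalar matrices in $\Gamma$; let $d$ be their number. In the coordinates $s=1/z_1$, $y=z_2/z_1$, the quotient map near that point is $(s,y)\mapsto(s^d,y)$ and the line is $y=y_0+cs$. So the line is immersed in $N$. The differential of the quotient map induces a non-zero holomorphic map from $\mathcal O(1)$ to its normal bundle in $N$, whence $c_1\ge3$. Theorem \ref{psh} gives the first assertion.

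Take $\rho$ strictly plurisubharmonic near $X_4$ with $|\rho|\le1$. The function $\ell=10\log(r/2)$ is plurisubharmonic on the end, less than $-2$ for $r\le\frac32$, and greater than $2$ for $r\ge3$. Let $\psi$ be $\rho$ on $X_{3/2}$, $\ell$ for $r\ge3$, and a regularized maximum of the two in between.
\end{proof}

\section{Second order estimate}\label{second}

We now bound the trace $\tau$, which corresponds to Yau's second order estimate. Throughout the section, (i) and (ii) hold and $\omega$ is a decaying solution of \eqref{CY}. Then $\tau\to2$ at infinity, so
\[
2\le\Lambda:=\sup_X\tau<\infty.
\]
Constants $C$ depend on the data, but not on $\Lambda$.

\begin{theorem}\label{trace}
We have $\Lambda\le C$, uniformly for compact families of data as in Theorem \ref{estimate}.
\end{theorem}

\subsection{An integral bound}
On the end, the eigenvalues of $\omega$ with respect to $\omega_E$ are $\lambda$ and $\lambda^{-1}$. Hence $\tau\ge2$ there, and
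\begin{equation}\label{algebra}
(\omega-\omega_E)^2=-(\tau-2)\,\omega_E^2,\qquad|\omega-\omega_E|^2=\tau(\tau-2).
\end{equation}
By Lemma \ref{L2} and \eqref{null}, $\int_X(\omega-\Omega)^2=0$. Since $\omega\wedge\Omega=\omega\wedge\chi>0$,
\begin{equation}\label{mass}
\int_{X\setminus X_1}(\tau-2)\,\omega_E^2=\int_{X_1}(\omega-\Omega)^2\le\int_{X_1}(\sigma+\Omega^2)\le C.
\end{equation}

\subsection{The estimate on the end}

\begin{proposition}\label{end}
There is $C_0$ such that if $R\ge1$ and $R^2\ge C_0\log\Lambda$, then $\tau\le3$ on $\{r\ge4R\}$.
\end{proposition}

\begin{proof}
Lift $\omega$ to $\{|z|\ge1\}\subset\C^2$. Fix $z_0$ with $|z_0|\ge4R$, and put $B=B_{2R}(z_0)$. On $B$ write $\omega=\ddbar u$, so that $\tau=\frac14\Delta u$. Let $\mu$ be the measure $(\tau-2)\,dy$ restricted to $B$, and define
\[
P(x)=\frac1{\pi^2}\int\frac{d\mu(y)}{|x-y|^2}=\frac2{\pi^2}\int_0^\infty\frac{\mu(B_s(x))}{s^3}\,ds.
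\]
Then $P\ge0$, and $-\frac14\Delta P=\tau-2$ on $B$.

For $x\in B$, the ball $B_1(x)$ lies in the end. Since $\omega$ is closed and positive, Lelong's formula shows that $s^{-2}\int_{B_s(x)}\tau$ is non-decreasing for $s\le1$. With \eqref{mass} and $\tau\le\Lambda$, this gives
\[
\mu(B_s(x))\le C\min\{\Lambda s^4,\ s^2,\ 1\}\qquad\text{for all }s>0.
\]
Splitting the integral at $s=\Lambda^{-1/2}$ and $s=1$, we find
\begin{equation}\label{P}
0\le P\le C\log\Lambda\qquad\text{on }B.
\end{equation}

The function $h=u-|z-z_0|^2+P$ is harmonic on $B$. So are the coefficients of the closed $(1,1)$-form
\[
\gamma=\ddbar h=\omega-\omega_E+\ddbar P.
\]
By \eqref{algebra}, \eqref{mass} and the Cauchy--Schwarz inequality,
\[
\int_B|\omega-\omega_E|\le C\int_B\big((\tau-2)+(\tau-2)^{1/2}\big)\le CR^2.
\]
Apply the mean value property to $\gamma$ with a smooth radial kernel of radius $R/2$, and move the two derivatives of $P$ onto the kernel. Writing $\ve=R^{-2}\log\Lambda$, we get on $B_{3R/2}(z_0)$
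\[
|\gamma|\le CR^{-4}\int_B|\omega-\omega_E|+CR^{-2}\sup_BP\le C\ve.
\]
By harmonicity, $|\nabla^j\gamma|\le C_j\ve R^{-j}$ on $B_{5R/4}(z_0)$. The Poincar\'e and Dolbeault lemmas on a ball, after scaling, give a function $h'$ on $B_R(z_0)$ with
\[
\ddbar h'=\gamma,\qquad|h'|\le C\ve R^2.
\]
Thus $\omega=\omega_E+\ddbar(h'-P)$ on $B_R(z_0)$. The function
\[
w(y)=R^{-2}(h'-P)(z_0+Ry)
\]
solves $\det(\delta_{ij}+w_{i\bar j})=1$ on the unit ball, and $|w|\le C\ve\le C/C_0$ by \eqref{P}. For $C_0$ large, Proposition \ref{Savin} gives $\tau(z_0)\le3$.
\end{proof}

\subsection{Proof of Theorem \ref{trace}}
Let $\psi$ be given by Proposition \ref{barrier}. Then $L\psi\ge0$ on $X$, and $L\psi\ge c\tr_\omega\chi$ on $X_1$ for some $c>0$. By Proposition \ref{TWY}, for a large constant $A$,
\[
L(\log\tau+A\psi)\ge0\qquad\text{on }X.
\]
Take $R=(1+C_0\log\Lambda)^{1/2}$. By Proposition \ref{end}, $\tau\le3$ on $\{r\ge4R\}$. The maximum principle on $X_{4R}$ gives
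\[
\log\tau\le\log3+A+10A\log(2R)\qquad\text{on }X_{4R}.
\]
Therefore
\[
\log\Lambda\le C+5A\log(1+C_0\log\Lambda),
\]
which bounds $\Lambda$.

By \eqref{Levi}, the same $\psi$ works for every structure that is $C^1$-close to $J$ and Euclidean outside $X_1$. So the bound is locally uniform in the data, and hence uniform on compact families. \qed

\section{Proof of Theorem \ref{estimate}}\label{higher}

\subsection{Higher derivatives}
The following bootstrap is standard; compare \cite[Section 4]{Don06}.

\begin{lemma}\label{bootstrap}
Let $\omega$ be a closed positive $(1,1)$-form of class $C^{1,1/2}$ on a coordinate ball, with $\omega^2=\sigma$. Then $\omega$ is smooth. On smaller balls its derivatives are bounded in terms of $\|\omega\|_{C^1}$, $J$ and $\sigma$.
\end{lemma}

\begin{proof}
A coordinate derivative $v=\partial_i\omega$ is closed and satisfies
\[
\Pi_Jv=-(\partial_i\Pi_J)\omega,\qquad2\,\omega\wedge v=\partial_i\sigma.
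\]
So its self-dual part for the metric of $\omega$ is a smooth function $F(x,\omega)$. Hence
\[
dv=0,\qquad d*v=2\,d\big(F(x,\omega)\big).
\]
This first order system has injective symbol, Lipschitz leading coefficients and bounded lower order terms. The $L^p$ estimates bound $v$ in $W^{1,p}$ for all $p<\infty$, and the Schauder estimates then bound all derivatives. Difference quotients justify the differentiations.
\end{proof}

\begin{lemma}\label{decay}
Assume {\rm(i)}. A solution of \eqref{CY} with all $C^k$ norms finite and with $\omega-\Omega\in L^2$ is decaying.
\end{lemma}

\begin{proof}
On the end, $\alpha=\omega-\omega_E$ is a closed $(1,1)$-form with $\alpha\wedge(\omega+\omega_E)=0$. It is therefore anti-self-dual and harmonic for the metric of $\omega+\omega_E$. Sum the interior $H^k$ estimates over unit balls.
\end{proof}

\subsection{The first derivative}

\begin{proof}[Proof of Theorem \ref{estimate}]
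Theorem \ref{trace} and $\omega^2=\sigma$ give $C^{-1}\chi\le\omega\le C\chi$. By Lemma \ref{bootstrap}, it remains to bound $\nabla\omega$.

Suppose that $\omega_j$ are decaying solutions for data in a compact family, and that $M_j=\sup_X|\nabla\omega_j|\to\infty$. Choose $x_j$ with $|\nabla\omega_j|(x_j)\ge M_j/2$. Take uniform coordinate charts centered at $x_j$ in which $J_j(x_j)=J_E$. Let $\hat\omega_j(y)$ be the form whose coefficients are those of $\omega_j$ at $y/M_j$. The forms $\hat\omega_j$ are closed and uniformly equivalent to $\omega_E$. Their first derivatives are uniformly bounded, and bounded away from zero at the origin.

The rescaled data converge smoothly to constant data. By Lemma \ref{bootstrap}, a subsequence of $\hat\omega_j$ converges smoothly on compact sets to a K\"ahler form on $\C^2$. This limit has constant determinant and non-constant coefficients, contradicting Proposition \ref{Liouville}.
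\end{proof}

\section{Proofs of Theorem \ref{existence} and Corollary \ref{further}}\label{applications}

\subsection{The Calabi--Yau equation}
We first connect $J$ to a compatible structure without creating spheres. If $\Omega$ is exact, any path of tamed structures has this property.

\begin{lemma}\label{path}
Assume {\rm(i)} and {\rm(ii)}. There is a smooth path $J_t$ of $\Omega$-tamed structures, Euclidean outside $X_2$, such that $J_0$ is $\Omega$-compatible, $J_1=J$, and there is no $J_t$-sphere for any $t\in[0,1]$.
\end{lemma}

\begin{proof}
For structures that are Euclidean outside $X_2$, the maximum principle for $r^2$ confines all spheres to the interior of $X_2$. The structure $J$ is regular because it has no spheres. Choose a generic compatible $J_0$ and a generic tamed path from $J_0$ to $J$.

The simple $J_t$-spheres in a class $A$, with $t$ varying, form a manifold of dimension $2c_1(A)-1$. If it is non-empty, then $c_1(A)\ge1$. Since $\Omega(A)>0$, \eqref{negative} gives $A\cdot A\le-1$. The adjunction inequality $A\cdot A\ge c_1(A)-2$ is then an equality. So every simple $J_t$-sphere is embedded, with $c_1=1$ and $A\cdot A=-1$.

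Suppose that a $J_t$-sphere exists for some $t$. By Gromov compactness, there is a least area $a>0$ among all such spheres. Spheres of area $a$ are simple and cannot bubble, so the set of $t$ for which one exists is closed. By Lemma \ref{automatic} with $m=0$, this set is also open. It therefore contains $t=1$, contradicting (ii).
\end{proof}

\begin{remark}\label{generic}
The same count shows that if $(X,\Omega)$ contains no symplectic $(-1)$-sphere, then (ii) holds for a generic tamed $J$ that is Euclidean outside $X_2$. The condition is open among such $J$ by Proposition \ref{barrier}, since a strictly plurisubharmonic function near $X_2$ excludes spheres.
\end{remark}

\begin{proof}[Proof of Theorem \ref{existence}]
Uniqueness follows as in \cite{Don06}. If $\omega$ and $\omega'$ are two solutions, then $(\omega-\omega')^2\le0$, with equality only where $\omega=\omega'$. Lemma \ref{L2} and \eqref{null} show that its integral vanishes.

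For existence, take $J_t$ from Lemma \ref{path} and put $\sigma_t=(1-t)\Omega^2+t\sigma$. Let $S$ be the set of $t\in[0,1]$ for which $(\Omega,J_t,\sigma_t)$ has a decaying solution. The form $\Omega$ is a solution at $t=0$.

\medskip\noindent{\bf Step 1.} \emph{Closedness of $S$.}
Let $t_j\in S$ converge to $t$, with solutions $\omega_j$. By Theorem \ref{estimate} they are uniformly positive and bounded in every $C^k$. By \eqref{algebra} and \eqref{mass}, $\omega_j-\Omega$ is bounded in $L^2$. A subsequence of $\omega_j$ converges smoothly on compact sets to a form $\omega$, and $\omega-\Omega\in\mathcal E$ by weak convergence. By Lemmas \ref{L2} and \ref{decay}, $\omega$ is a decaying solution at time $t$.

\medskip\noindent{\bf Step 2.} \emph{Openness of $S$.}
Let $\omega$ be a decaying solution at time $s$, and use its metric. By \eqref{null}, $\|\alpha\|_{L^2}^2=2\|\alpha^+\|_{L^2}^2$ for $\alpha\in\mathcal E$. So the map
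\[
\mathcal E\longrightarrow L^2(\Lambda^+),\qquad\alpha\longmapsto\alpha^+,
\]
is injective with closed range. A self-dual $L^2$ form $\beta$ orthogonal to the range is closed, hence harmonic and smooth. Lemma \ref{L2} gives $\|\beta\|_{L^2}^2=\int_X\beta\wedge\beta\le0$. Thus the map is an isomorphism. The metric has bounded geometry, so the interior estimates for $d\alpha=0$, $d*\alpha=2d\alpha^+$ show that it restricts to an isomorphism $\mathcal E\cap H^4\to H^4(\Lambda^+)$.

For $t$ near $s$ and $\alpha\in\mathcal E\cap H^4$, define
\[
G(t,\alpha)=\big(\Pi_{J_s}\Pi_{J_t}(\omega+\alpha),\ (\omega+\alpha)^2-\sigma_t\big).
\]
The forms $\Pi_{J_t}\omega$ and $\omega^2-\sigma_t$ have compact support, and $H^4$ is an algebra. So $G$ is a smooth map into pairs consisting of a $J_s$-anti-invariant $2$-form and a $4$-form, both in $H^4$. Its derivative in $\alpha$ at $(s,0)$ is $(\Pi_{J_s}\alpha,\,2\omega\wedge\alpha)$, which is equivalent to $\alpha^+$.

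The implicit function theorem gives small $\alpha_t$ with $G(t,\alpha_t)=0$. For $t$ near $s$, the projection $\Pi_{J_s}$ is injective on $J_t$-anti-invariant forms, so $\omega+\alpha_t$ has type $(1,1)$ for $J_t$. Since $H^4\subset C^{1,1/2}$, this form is positive. Lemmas \ref{bootstrap}, \ref{L2} and \ref{decay} show that it is a decaying solution.

Hence $S=[0,1]$.
\end{proof}

\subsection{The Levi problem and the projective plane}

\begin{proof}[Proof of Corollary \ref{further}]
(1) The space of complex structures tamed by a linear symplectic form is contractible. So the restriction of $J$ to a neighborhood of a compact set extends to an $\omega_E$-tamed structure on $\R^4$ that is standard at infinity. Proposition \ref{barrier} gives the first assertion. The second follows from a theorem of Diederich--Sukhov \cite{DS08}: in an almost complex manifold that carries a strictly plurisubharmonic function, every relatively compact Levi convex domain with $C^3$ boundary is Stein.

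(2) A $J$-holomorphic line is embedded and has $c_1=3$. Every $J$-sphere has positive degree and so meets it. Theorem \ref{psh} therefore gives $\rho\in C^\infty(\CP^2)$ that is strictly plurisubharmonic on $\CP^2\setminus U$. By Proposition \ref{TWY}, for large $A$ we have $L(\log\tau+A\rho)>0$ on $\CP^2\setminus U$. The maximum of $\log\tau+A\rho$ is thus attained in $U$, which proves the inequality. The same $\rho$ and $A$ work for nearby data. The derivative bounds follow from the argument of Section \ref{higher}.
\end{proof}

\end{document}
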